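\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}

\newtheorem{IntroTheorem}{Theorem}
\renewcommand{\theIntroTheorem}{\Alph{IntroTheorem}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Empty}[Theorem]{}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Rm}{\R^m}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\veps}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\nor}[1]{[\![#1]\!]}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\rmdiv}{div}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\osc}{osc}
\renewcommand{\leq}{\leqslant}
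\renewcommand{\geq}{\geqslant}

\begin{document}

\title[The optimal modulus for the divergence equation]{Divergences of $C^1$ vector fields: a pointwise characterisation and the optimal modulus of continuity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $m\geq2$. We show that a distribution on an open subset of $\Rm$ is the divergence of a $C^1$ vector field if and only if one infinitesimal quantity vanishes at each point. This quantity also measures how far the best solution is from being $C^1$, which sharpens a characterisation due to De Pauw. We then find the exact threshold of solvability: all functions with modulus of continuity $\omega$ are divergences of $C^1$ vector fields if and only if $\sum_n\omega(1/n!)<\infty$. This is strictly weaker than Dini's condition, which we show to be the exact threshold for linear solution operators. As consequences, the divergence on $C^1$ has no continuous linear right inverse, as De Pauw conjectured, and the best constant in Ornstein's mixed derivative inequality for trigonometric polynomials of degree $N$ has order $\log N/\log\log N$.
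\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

How continuous must a function $f$ be for the equation $\rmdiv v=f$ to have a continuously differentiable solution? On the line, continuity is enough. In $\Rm$, $m\geq2$, the usual solution is the gradient of the Newtonian potential. It is $C^1$ if $f$ has a modulus of continuity $\omega$ satisfying Dini's condition
\begin{equation}\label{eq.dini}
\sum_n\omega(2^{-n})<\infty,
\end{equation}
see \cite[Problem 4.2]{GT}. Berselli and Longo \cite{BL} treat the Dirichlet problem under the same assumption. To our knowledge, no weaker condition on $\omega$ was known to suffice.

Some condition is needed. Preiss \cite{Pr} found continuous data with no locally Lipschitz solution. McMullen \cite{McM} and Dacorogna, Fusco and Tartar \cite{DFT} derived obstructions from Ornstein's non-inequality \cite{Or}, and Curc\u a \cite{Cu} did so from Riesz products. The equation is underdetermined, however, so the failure of the Newtonian solution beyond \eqref{eq.dini} does not locate the threshold.

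De Pauw \cite{DP} recently characterised the divergences of $C^1$ vector fields by duality. Let $\calD_\#(U)$ be the space of test functions in $U$ with integral zero. For $u\in\calD_\#(\Rm)$ put
\[
\bG(u)=\sup\Big\{\int u\vphi\ \Big|\ \Lip\vphi\leq1\Big\},\qquad \nor{u}=\sum_{i=1}^m\bG(D_iu).
\]
His main theorem states that a linear form $F$ on $\calD_\#(\Rm)$ is the divergence of a $C^1$ vector field if and only if, for all $\veps>0$ and $k$, there is $\theta>0$ with
\begin{equation}\label{eq.dp}
|\langle u,F\rangle|\leq\theta\,\bG(u)+\veps\nor{u}\qquad\text{whenever }\spt u\subset B(0,k).
\end{equation}
He deduced that continuous functions in $W^{1,m}_\loc$ are such divergences, and that some continuous divergences of Lipschitz vector fields are not.

Our first result replaces \eqref{eq.dp} by a pointwise condition involving only one norm, and makes it quantitative. For a distribution $F$ and a locally Lipschitz vector field $v$ on an open set $\Omega\subset\Rm$, define
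\begin{align*}
\tau_F(x)&=\lim_{r\to0}\ \sup\big\{\langle u,F\rangle\mid u\in\calD_\#(U(x,r)),\ \nor{u}\leq1\big\},\\
\eta_v(x)&=\inf\big\{\Lip(v-M,U(x,r))\mid r>0,\ M:\Rm\to\Rm\text{ linear}\big\}.
\end{align*}
Thus $\eta_v(x)=0$ exactly when $v$ is strictly differentiable at $x$.

\begin{IntroTheorem}[Pointwise characterisation, see \ref{T.char}]
A distribution $F$ on $\Omega$ is the divergence of a $C^1$ vector field if and only if $\tau_F$ vanishes identically. It is the divergence of a locally Lipschitz vector field if and only if $\tau_F$ is finite everywhere. In that case every locally Lipschitz solution satisfies $\eta_v\geq\tau_F$, and there is one such that
\[
\eta_v(x)\leq C(m)\,\tau_F(x)\qquad\text{for all }x\in\Omega.
\]
\end{IntroTheorem}

In particular, a single solution is strictly differentiable at every point where some solution is. The substance of the paper lies in estimating $\tau_f$ from both sides, which answers the opening question. Moduli of continuity are taken to be concave, see \ref{P.mod}.

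\begin{IntroTheorem}[The optimal modulus, see \ref{C.suff}, \ref{T.nolip} and \ref{T.noC1}]
For $m\geq2$ and a modulus of continuity $\omega$, the following are equivalent.
\begin{enumerate}
\item[(A)] $\displaystyle\sum_n\omega(1/n!)<\infty$, that is, $\displaystyle\int_0^{1/16}\frac{\omega(t)}{t\log\log(1/t)}\,dt<\infty$.
\item[(B)] On every open set $\Omega\subset\Rm$, every $f\in C^\omega_\loc(\Omega)$ is the divergence of a $C^1$ vector field.
\item[(C)] Every $f\in C_c^\omega(\Rm)$ is the divergence of a locally Lipschitz vector field.
\item[(D)] Every $f\in C_c^\omega(\Rm)$ which is the divergence of a Lipschitz vector field is also the divergence of a $C^1$ vector field.
\end{enumerate}
\end{IntroTheorem}

For example, the modulus given near $0$ by
\begin{equation}\label{eq.example}
\omega_\beta(t)=\Big(\log\frac1t\Big)^{-1}\Big(\log\log\frac1t\Big)^{-\beta}
\end{equation}
satisfies (A) if and only if $\beta>0$, whereas \eqref{eq.dini} requires $\beta>1$. We prove more than (A) $\Rightarrow$ (B): it suffices that $\sum_n\osc(f,B(x,1/n!))$ converge locally uniformly in $x$.

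The factorial arises as follows. We solve the equation one block of scales at a time. Suppose the solution built so far has derivative close to a matrix $N$ near some point. Suppose also that the next block has amplitude $\veps$ and that its extreme scales have ratio $L$. We solve for this block with a field $w$ such that $|Dw|\lesssim\veps L$, while the component of $Dw$ along $N$ is $O(\veps)$, \emph{independently of $L$}. This is possible for every $N$, by integrating successively along the vectors of a complex Schur basis. Then $|N+Dw|^2$ exceeds $|N|^2$ by $O(\veps|N|+\veps^2L^2)$. Since the $k^{th}$ amplitude is $O(1/k)$, the $k^{th}$ ratio may be a small power of $k$. Conversely, a Riesz product whose consecutive frequencies have ratio $k^2$ detects a fixed fraction of the $k^{th}$ amplitude, up to summable errors.

Several ideas here have precedents. Choosing each increment nearly orthogonal to the current value is the mechanism of Uchiyama's constructive decomposition of BMO \cite{Uc}, and is dual to the convexity arguments of \cite{ASW,St}. Splitting frequencies so as to integrate in one variable at a time, within a nonlinear construction, goes back to Bourgain and Brezis \cite{BB}. Our counterexample is a quantitative version of the laminates and Riesz products of \cite{CFM,Cu,KW}.

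The construction is nonlinear, and it has to be.

\begin{IntroTheorem}[Linear solution operators, see \ref{T.lin} and \ref{C.lin}]
Lipschitz solutions in $U(0,1)$ can be chosen to depend linearly and boundedly on data $f\in C^\omega$ supported in $B(0,2)$ if and only if \eqref{eq.dini} holds. The divergence, as a map from $C^1(\Rm;\Rm)$ onto its range, has no continuous linear right inverse.
\end{IntroTheorem}

The second assertion was conjectured in the introduction of \cite{DP}. The proof is an averaging argument, in the tradition of \cite{BB}.

Our last application concerns the least constant $K_N$ such that
\begin{equation}\label{eq.KN}
\|D_1D_2\phi\|_{L_1}\leq K_N\big(\|D_1^2\phi\|_{L_1}+\|D_2^2\phi\|_{L_1}\big)
\end{equation}
for trigonometric polynomials $\phi$ of degree at most $N$ on $\mathbb{T}^2$. Ornstein's theorem says that $K_N\to\infty$. Kazaniecki and Wojciechowski \cite{KW} proved that $(\log N)^{1/2}\lesssim K_N\lesssim\log N$, and conjectured that the optimal exponent is $1$. This is true, but the exponent is not attained.

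\begin{IntroTheorem}[The constant in Ornstein's non-inequality, see \ref{T.orn}]
$K_N\asymp\log N/\log\log N$ as $N\to\infty$.
\end{IntroTheorem}

We do not give a formula for $\tau_f$ free of test functions. No upper bound on oscillation can be necessary for an individual $f$, since every continuous function of $x_1$ alone is a $C^1$ divergence. Theorem B does not contain De Pauw's $W^{1,m}$ theorem, and we do not discuss boundary conditions.

Section 2 fixes notation and Section 3 proves Theorem A. The two directions of Theorem B occupy Sections 4 and 5. Theorems C and D are proved in Sections 6 and 7.

\section{Notation and preliminaries}

\begin{Empty}[Euclidean notation]
Throughout, $m\geq2$ and $\Omega\subset\Rm$ is open. Open and closed balls are denoted by $U(a,r)$ and $B(a,r)$. For matrices, $M:N=\sum M_{pq}N_{pq}$ and $|M|^2=M:M$. For a vector field, $(Dv)_{pq}=D_qv_p$ and $\Lip(v,S)=\max_p\Lip(v_p|_S)$. The letter $C$ denotes positive constants which depend only on $m$, unless stated otherwise. We use $\widehat\mu(\xi)=\int e^{-iy\cdot\xi}\,d\mu(y)$, and $G_r$ is the Gaussian with $\widehat{G_r}(\xi)=e^{-r^2|\xi|^2}$.
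\end{Empty}

\begin{Empty}[The quantities $\tau_F$ and $\eta_v$]\label{P.tau}
By truncation, cutoff and mollification, the supremum defining $\bG$ may be restricted to test functions $\vphi$, as it is in \cite{DP}. Integration by parts gives
\begin{equation}\label{eq.dual}
\nor{u}=\sup\Big\{\int u\rmdiv v\ \Big|\ \Lip(v,\Rm)\leq1\Big\}.
\end{equation}
For an open ball $U\subset\Omega$ we put
\[
\|F\|_U=\sup\{\langle u,F\rangle\mid u\in\calD_\#(U),\ \nor{u}\leq1\}\in[0,\infty].
\]
This increases with $U$. In $F$ it is subadditive, and lower semicontinuous for the convergence of distributions. Hence $\tau_F(x)=\inf_r\|F\|_{U(x,r)}$ is subadditive in $F$ and upper semicontinuous in $x$.

The map $v\mapsto\eta_v(x)$ is a seminorm. It vanishes for all $x$ if and only if $v$ is strictly differentiable everywhere, that is, of class $C^1$. If $\psi\geq0$ is smooth then
\begin{equation}\label{eq.prod}
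\eta_{\psi v}(x)\leq\psi(x)\,\eta_v(x).
\end{equation}
Indeed, $\psi v=\psi(x)v+(\psi-\psi(x))v(x)+(\psi-\psi(x))(v-v(x))$. The second term is smooth, and the third has Lipschitz constant $O(r)$ on $U(x,r)$.
\end{Empty}

\begin{Empty}[Moduli of continuity]\label{P.mod}
A modulus of continuity is a nonzero, continuous, nondecreasing, concave function $\omega:[0,\infty)\to[0,\infty)$ with $\omega(0)=0$. In particular, $\omega(t)/t$ is nonincreasing. We put
\[
[f]_\omega=\sup_{x\neq y}\frac{|f(x)-f(y)|}{\omega(|x-y|)},
\]
and define $C^\omega$, $C^\omega_c$ and $C^\omega_\loc$ accordingly. The integral of $1/(t\log\log(1/t))$ over $[1/(n+1)!,1/n!]$ tends to $1$ as $n\to\infty$. So the two forms of condition (A) in Theorem B are equivalent.
\end{Empty}

\begin{Empty}[Three classical facts]\label{P.facts}\leavevmode
\begin{enumerate}
\item[(A)] {\it If $g:\Rm\to\R$ is Lipschitz, supported in $B(a,r)$, and $\int g=0$, then $g=\rmdiv z$ for some $z\in C^1(\Rm;\Rm)$ supported in $B(a,r)$ with $\Lip z\leq Cr\Lip g$.}

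On a ball, Bogovski\u\i's operator solves the equation boundedly from the mean zero functions in $W_0^{1,2m}$ to $W_0^{2,2m}$, see \cite[Theorem III.3.3]{Ga}. Apply Sobolev's embedding and rescale.
\item[(B)] {\it Every locally Lipschitz function $g$ on $\Omega$ is the divergence of a $C^1$ vector field on $\Omega$.}

The equation $\triangle\phi=g$ has a solution in $\Omega$ by \cite[Theorem 4.4.6]{Ho}, and $\phi\in C^2(\Omega)$ by \cite[Lemma 4.2]{GT} and Weyl's lemma.
\item[(C)] {\it Let $\mathcal{U}$ be a family of open sets with union $V$. There are closed balls $B_s$ of radii $r_s\leq1$, each contained in a member of $\mathcal{U}$, which form a locally finite family in $V$ with overlap at most $C$. There is a smooth partition of unity $(\psi_s)$ on $V$ with $\spt\psi_s\subset B_s$ and $|D^i\psi_s|\leq Cr_s^{-i}$ for $i=0,1,2$.}

This is Whitney's partition of unity, see \cite[3.1.13]{Fe}.
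\end{enumerate}
\end{Empty}

\section{Necessary and sufficient condition for membership in $\rmdiv(C^1(\Omega;\Rm))$}

In this section $F$ is a distribution on $\Omega$. The first lemma is a local form of the duality in \cite[Theorem 7.2]{DP}.

\begin{Lemma}\label{L.dual}
Let $U\subset\Omega$ be an open ball and $0\leq t<\infty$. Then $\|F\|_U\leq t$ if and only if there is $v:U\to\Rm$ such that $\Lip(v,U)\leq t$ and $\rmdiv v-F$ is constant in $U$.
\end{Lemma}

\begin{proof}
Given $v$, extend each component to $\Rm$ with the same Lipschitz constant and use \eqref{eq.dual}.

Conversely, consider the linear forms $u\mapsto-\int\nabla u\cdot v$ on $\calD_\#(U)$, where $v(0)=0$ and $\Lip(v,\Rm)\leq t$. They form a convex set, which is compact for pointwise convergence by Ascoli's theorem. If $F$ did not belong to it, separation and \eqref{eq.dual} would give $u\in\calD_\#(U)$ with $\langle u,F\rangle>t\nor{u}$. Finally, a distribution on $U$ which vanishes on $\calD_\#(U)$ is constant.
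\end{proof}

The constant can be removed by adding a multiple of the identity to $v$. This does not change $\eta_v$.

\begin{Lemma}[Gluing]\label{L.glue}
Let $\Omega$ be the union of open sets $U_\alpha$, and let $v_\alpha$ be a locally Lipschitz solution of $\rmdiv v_\alpha=F$ in $U_\alpha$. There is a locally Lipschitz solution $v$ in $\Omega$ such that each $x\in\Omega$ lies in some $U_\alpha$ with $\eta_v(x)\leq\eta_{v_\alpha}(x)$.
\end{Lemma}

\begin{proof}
Take a locally finite smooth partition of unity $(\psi_j)$, with $\psi_j$ compactly supported in $U_{\alpha(j)}$. The field $w=\sum\psi_jv_{\alpha(j)}$ has divergence $F+g$, where $g=\sum\nabla\psi_j\cdot v_{\alpha(j)}$ is locally Lipschitz. By \ref{P.facts}(B), $g=\rmdiv z$ with $z\in C^1$. Put $v=w-z$. By \eqref{eq.prod}, $\eta_v(x)$ is at most the convex combination $\sum\psi_j(x)\eta_{v_{\alpha(j)}}(x)$.
\end{proof}

\begin{Lemma}[Cutoff]\label{L.cut}
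Let $B=B(a,r)$, and let $\psi\in\calD(\Rm)$ be supported in $B$ with $|D^i\psi|\leq Ar^{-i}$ for $i=0,1,2$. Let $v:B\to\Rm$ be Lipschitz with $\int\psi\rmdiv v=0$. There is a vector field $\tilde v$ supported in $B$ such that
\[
\rmdiv\tilde v=\psi\rmdiv v,\qquad\tilde v-\psi v\in C^1(\Rm;\Rm),\qquad\Lip\tilde v\leq CA\Lip(v,B).
\]
\end{Lemma}

\begin{proof}
The function $g=\nabla\psi\cdot(v-v(a))$ has integral zero, and $\Lip g\leq CAr^{-1}\Lip(v,B)$. With $z$ from \ref{P.facts}(A), put $\tilde v=\psi\,(v-v(a))-z$.
\end{proof}

\begin{Lemma}[Extension modulo $C^1$]\label{L.ext}
Let $z$ be locally Lipschitz and divergence free on an open set $V$, with $\eta_z<t$ on $V$. There is a divergence free $\tilde z:\Rm\to\Rm$ such that $\|\tilde z\|_\infty+\Lip\tilde z\leq Ct$ and $\tilde z-z\in C^1(V;\Rm)$.
\end{Lemma}

\begin{proof}
Apply \ref{P.facts}(C) to the family of open balls $U\subset V$ such that $\Lip(z-M,U)<t$ for some linear $M$. Since $\rmdiv z=0$, such an $M$ has trace at most $mt$ in absolute value. So there are trace-free $M_s$ with $\Lip(z-M_s,B_s)\leq2t$.

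Lemma \ref{L.cut}, applied to $z-M_s$ and $\psi_s$, gives a divergence free $z_s$ supported in $B_s$ with $z_s-\psi_sz\in C^1$ and $\|z_s\|_\infty+\Lip z_s\leq Ct$. By bounded overlap, all finite sums of the $z_s$ satisfy the same bound with a larger $C$. They converge pointwise and boundedly, and $\tilde z=\sum_sz_s$ has the required properties.
\end{proof}

\begin{Theorem}\label{T.char}
If $v$ is locally Lipschitz and $\rmdiv v=F$, then $\tau_F\leq\eta_v<\infty$. Conversely, if $\tau_F$ is finite everywhere, there is a locally Lipschitz $v$ with $\rmdiv v=F$ and $\eta_v\leq C\tau_F$ on $\Omega$. In particular, $F\in\rmdiv(C^1(\Omega;\Rm))$ if and only if $\tau_F=0$ on $\Omega$.
\end{Theorem}

\begin{proof}
{\bf (i)} The first assertion follows from Lemma \ref{L.dual} applied to $v-M$.

{\bf (ii)} Assume that $\tau_F$ is finite. The open sets $V_n=\{\tau_F<2^{-n}\}$, $n\in\Z$, decrease with $n$ and cover $\Omega$. By Lemmas \ref{L.dual} and \ref{L.glue}, there is a locally Lipschitz solution $v_n$ in $V_n$ with $\eta_{v_n}<2^{-n}$. On $V_{n+1}$ the field $z_n=v_{n+1}-v_n$ is divergence free and $\eta_{z_n}<2^{1-n}$. Let $\tilde z_n$ be given by Lemma \ref{L.ext}. Then
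\[
w_n=v_n+\sum_{l\geq n}\tilde z_l
\]
is a locally Lipschitz solution in $V_n$.

{\bf (iii)} For $p\geq n$ we have, on $V_p$,
\[
w_n=v_p+\sum_{n\leq l<p}(\tilde z_l-z_l)+\sum_{l\geq p}\tilde z_l.
\]
The middle sum is $C^1$ on $V_p$, and the last has Lipschitz constant at most $C2^{-p}$. Thus $\eta_{w_n}\leq C2^{-p}$ on $V_p$ for every $p\geq n$. Hence $\eta_{w_n}\leq2C\tau_F$ on $V_n$. It remains to glue the $w_n$ by Lemma \ref{L.glue}.
\end{proof}

\begin{Remark}
The sufficiency of \eqref{eq.dp} is a special case. That condition gives $|\langle u,F\rangle|\leq c_k\|u\|_{L_1}$ for $\spt u\subset B(0,k)$, by \cite[3.1(B)]{DP}, so $F$ extends to a distribution. Moreover, $\bG(u)\leq Cr\nor{u}$ when $u$ is supported in a ball of radius $r$, by \cite[4.3 and 4.5]{DP}. Hence \eqref{eq.dp} implies $\tau_F=0$.
\end{Remark}

\section{Sufficient condition in terms of oscillation}

For a measure $\mu$ on $\Rm$ or $\R^2$ we put
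\[
\|\mu\|_*=\int(1+|y|)^{m+2}\,d|\mu|(y).
\]
This norm is submultiplicative under convolution.

\begin{Lemma}[A kernel adapted to a matrix]\label{L.kernel}
For every real $m\times m$ matrix $N$ there is an $\Rm$-valued measure $K$ on $\Rm$ such that $N:DK$ is a measure and
\[
\rmdiv K=\delta_0-G_1,\qquad\|K\|_*\leq C,\qquad\|N:DK\|_*\leq C|N|.
\]
\end{Lemma}

\begin{proof}
{\bf (i)} Identify $\R^2$ with $\mathbb{C}$. Each of the four functions
\begin{equation}\label{eq.four}
e^{-|z|^2},\qquad ze^{-|z|^2},\qquad1-e^{-|z|^2},\qquad\frac{1-e^{-|z|^2}}{z}=\int_0^1\bar z\,e^{-t|z|^2}\,dt
\end{equation}
is the Fourier transform of a complex measure $\nu$ on $\R^2$ with $\|\nu\|_*\leq C$. For the last one, note that the first derivatives of the heat kernel at time $t\leq1$ have norm at most $Ct^{-1/2}$.

Let $\zeta=\alpha+i\beta\in\mathbb{C}^m$ be a unit vector. The map $(s,t)\mapsto s\alpha+t\beta$ from $\R^2$ to $\Rm$ is $1$-Lipschitz. The image of $\nu$ under this map therefore has norm at most $\|\nu\|_*$. Its Fourier transform is $\xi\mapsto\widehat\nu(\zeta\cdot\xi)$, where the dot product is bilinear.

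{\bf (ii)} By Schur's theorem, $\mathbb{C}^m$ has an orthonormal basis $\zeta_1,\ldots,\zeta_m$ such that
\[
N^t\zeta_j=\sum_{l\leq j}t_{lj}\zeta_l,\qquad|t_{lj}|\leq|N|.
\]
For $\xi\in\Rm$ put $z_j=\zeta_j\cdot\xi$, so that $\sum|z_j|^2=|\xi|^2$. Define
\[
a_j(\xi)=\frac{1-e^{-|z_j|^2}}{z_j}\prod_{l<j}e^{-|z_l|^2}.
\]
The function $a_j$ is a product of at most $m$ functions from \eqref{eq.four}, evaluated at the $z_l$. So is $z_la_j$ whenever $l\leq j$. By (i), all of these are Fourier transforms of measures of norm at most $C$.

{\bf (iii)} Define $K$ by $\widehat K=-i\sum_ja_j\zeta_j$. The Fourier transform of $\rmdiv K$ is the telescoping sum $\sum_jz_ja_j=1-e^{-|\xi|^2}$. That of $N:DK$ is
\[
\sum_ja_j\,\zeta_j\cdot N\xi=\sum_j\sum_{l\leq j}t_{lj}\,z_la_j.
\]
The bounds follow from (ii). Finally, replace $K$ by its real part.
\end{proof}

We use the approximate identity $S_rf=2G_r*f-G_r*G_r*f$, whose multiplier is $1-(1-\widehat{G_r})^2$.

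\begin{Proposition}\label{P.main}
Let $f:\Rm\to\R$ be bounded and continuous. Let $r_0>\cdots>r_n>0$ satisfy $L_k:=r_k/r_{k+1}\geq2$, and put
\[
\veps_k(x)=\sup_{y\in\Rm}\frac{|f(y)-f(x)|}{1+|y-x|/r_k}.
\]
There is $v\in C^2(\Rm;\Rm)$ such that $\rmdiv v=S_{r_n}f-S_{r_0}f$ and
\[
\|Dv\|_\infty\leq C\,\Big\|\sum_{k<n}\veps_k\Big\|_\infty+C\Big(\sum_{k<n}L_k^2\|\veps_k\|_\infty^2\Big)^{1/2}.
\]
\end{Proposition}

\begin{proof}
{\bf (i)} Put $s_k=(r_k^2-r_{k+1}^2)^{1/2}$, so that $r_{k+1}\leq r_k/2\leq s_k\leq r_k$. Define
\[
h_k=2f-G_{r_k}*f-G_{r_{k+1}}*f,\qquad g_k=G_{r_{k+1}}*h_k.
\]
Since $G_{r_k}=G_{s_k}*G_{r_{k+1}}$, a comparison of multipliers gives
\begin{equation}\label{eq.block}
S_{r_{k+1}}f-S_{r_k}f=g_k-G_{s_k}*g_k.
\end{equation}
Subtracting the constant $f(x)$ from $f$ changes neither $h_k$ nor $g_k$. Also,
\[
|f(y-z)-f(x)|\leq\veps_k(x)(1+|y-x|/r_k)(1+|z|/r_k).
\]
Therefore, for all $x$ and $y$,
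\begin{equation}\label{eq.g}
|h_k(y)|+|g_k(y)|\leq C\veps_k(x)(1+|y-x|/r_k).
\end{equation}
Taking $x=y$ gives $\|h_k\|_\infty\leq C\|\veps_k\|_\infty$. Hence $\|D^ig_k\|_\infty\leq C\|\veps_k\|_\infty r_{k+1}^{-i}$ for $i=0,1,2$.

{\bf (ii)} We define $v_0=0$ and $v_{k+1}=v_k+w_k$ inductively. Fix $\psi\in\calD(\Rm)$, nonnegative and supported in $[-1,1]^m$, with $\sum_{a\in\Z^m}\psi(\cdot-a)=1$. Suppose that $v_k\in C^2$ is known, and abbreviate $s=s_k$. For $a\in\Z^m$ put
\[
N_a=Dv_k(sa),\qquad g_{k,a}=\psi(\cdot/s-a)\,g_k,\qquad d_a(x)=1+|x/s-a|.
\]
Let $K_a$ be associated with $N_a$ in Lemma \ref{L.kernel}, let $\mu_a=N_a:DK_a$, and set
\[
w_{k,a}(x)=s\int g_{k,a}(x-sy)\,dK_a(y),\qquad w_k=\sum_{a\in\Z^m}w_{k,a}.
\]
Then
\[
\rmdiv w_{k,a}=g_{k,a}-G_s*g_{k,a},\qquad N_a:Dw_{k,a}(x)=\int g_{k,a}(x-sy)\,d\mu_a(y).
\]
In these integrals only points $y$ with $1+|y|\geq d_a(x)/(1+\sqrt m)$ contribute. Write $b_k=L_k\|\veps_k\|_\infty$. The bound on $\|K_a\|_*$ and step (i) give
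\begin{equation}\label{eq.w}
|D^iw_{k,a}(x)|\leq Cb_k\,r_{k+1}^{1-i}\,d_a(x)^{-m-2},\qquad i=0,1,2.
\end{equation}
By \eqref{eq.g}, $\|g_{k,a}\|_\infty\leq C\veps_k(x)d_a(x)$ for every $x$. So the bound on $\|\mu_a\|_*$ gives
\begin{equation}\label{eq.Nw}
|N_a:Dw_{k,a}(x)|\leq C|N_a|\,\veps_k(x)\,d_a(x)^{-m-1}.
\end{equation}
Note that $\sum_ad_a(x)^{-m-1}\leq C$. By \eqref{eq.w}, $w_k$ is $C^2$, with
\[
\|Dw_k\|_\infty\leq Cb_k,\qquad\|D^2w_k\|_\infty\leq Cb_k/r_{k+1}.
\]
Its divergence is \eqref{eq.block}. Thus $v=v_n$ has the required divergence.

{\bf (iii)} Let $H=\max_{k\leq n}\|Dv_k\|_\infty$, which is finite, and let $b_k'=\sum_{j<k}2^{j+1-k}b_j$. Since $r_k\leq2^{j+1-k}r_{j+1}$ for $j<k$, we have $\|D^2v_k\|_\infty\leq Cb_k'/r_k$. Therefore $|Dv_k(x)-N_a|\leq Cb_k'd_a(x)$. Together with \eqref{eq.w} and \eqref{eq.Nw}, this yields
\[
Dv_k(x):Dw_k(x)=\sum_aN_a:Dw_{k,a}(x)+\sum_a(Dv_k(x)-N_a):Dw_{k,a}(x)\leq CH\veps_k(x)+Cb_kb_k'.
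\]
Consequently,
\[
|Dv_{k+1}(x)|^2\leq|Dv_k(x)|^2+CH\veps_k(x)+C(b_kb_k'+b_k^2).
\]
By Young's convolution inequality, $\sum(b_k')^2\leq4\sum b_k^2$. Summing in $k$ and taking suprema, we obtain
\[
H^2\leq CH\Big\|\sum_{k<n}\veps_k\Big\|_\infty+C\sum_{k<n}b_k^2,
\]
and the estimate follows.
\end{proof}

For $f\in C(\Omega)$ and $x\in\Omega$ define
\[
\kappa_f(x)=\inf_{n,r}\ \sup_{y\in U(x,r)}\ \sum_{k\geq n}\osc\big(f,B(y,1/k!)\big),
\]
where $n$ and $r>0$ are subject to $B(x,r+1/n!)\subset\Omega$.

\begin{Theorem}\label{T.osc}
For every $f\in C(\Omega)$ we have $\tau_f\leq C\kappa_f$ on $\Omega$.
\end{Theorem}

\begin{proof}
{\bf (i)} Let $\kappa_f(x_0)<t<\infty$. Multiply $f$ by a smooth cutoff with values in $[0,1]$, equal to $1$ near $x_0$ and with small support. This leaves $\tau_f(x_0)$ unchanged, and increases oscillations on small balls of radius $\varrho$ by $O(\varrho)$ at most. So we may assume that $f\in C_c(\Rm)$ and that, for some $n_1$,
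\[
\sum_{k\geq n_1}o(x,1/k!)\leq t\quad\text{for all }x\in\Rm,\qquad\text{where }o(x,\varrho)=\osc(f,B(x,\varrho)).
\]
Choose $r_k=2^{-k}(k!)^{-1/4}$, so that $L_k=2(k+1)^{1/4}$, and let $p=4n_1$. Since $(4j)!\geq(j!)^4$, we have $r_{4j}\leq1/j!$. Therefore
\begin{equation}\label{eq.osum}
\sum_{k\geq p}o(x,r_k)\leq4t\qquad\text{for all }x.
\end{equation}

{\bf (ii)} The terms of \eqref{eq.osum} are nonincreasing, so $o(x,r_k)\leq8t/(k+1)$ for $k\geq2p$. Subdividing segments shows that $\|\veps_k\|_\infty\leq\sup_xo(x,r_k)$. Hence
\[
\sum_{k\geq2p}L_k^2\|\veps_k\|_\infty^2\leq Ct^2\sum_k(k+1)^{-3/2}\leq Ct^2.
\]

{\bf (iii)} Let $k\geq p$. In the definition of $\veps_k(x)$, distinguish the cases $|y-x|\leq r_k$, then $r_{l+1}<|y-x|\leq r_l$ with $p\leq l<k$, and finally $|y-x|>r_p$. This gives
\[
\veps_k(x)\leq\sum_{l=p}^k2^{l+1-k}o(x,r_l)+2^{p+1-k}\|f\|_\infty.
\]
By \eqref{eq.osum}, we can fix $n\geq2p$ such that $\sum_{k\geq n}\veps_k(x)\leq17t$ for all $x$.

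{\bf (iv)} Apply Proposition \ref{P.main} to the radii $r_n>\cdots>r_{n'}$. By \eqref{eq.dual}, $\|S_{r_{n'}}f-S_{r_n}f\|_U\leq Ct$ for every ball $U$. Letting $n'\to\infty$ gives $\|f-S_{r_n}f\|_U\leq Ct$. The function $S_{r_n}f$ is smooth, so $\tau_{S_{r_n}f}=0$ by \ref{P.facts}(B) and Theorem \ref{T.char}. Thus $\tau_f(x_0)\leq Ct$.
\end{proof}

\begin{Corollary}\label{C.suff}
Let $f\in C(\Omega)$. If the tails of $\sum_n\osc(f,B(x,1/n!))$ tend to zero locally uniformly in $x\in\Omega$, then $f\in\rmdiv(C^1(\Omega;\Rm))$. In particular, this holds when $f\in C^\omega_\loc(\Omega)$ and $\sum_n\omega(1/n!)<\infty$.
\end{Corollary}

\begin{proof}
We have $\kappa_f=0$. Apply Theorems \ref{T.osc} and \ref{T.char}.
\end{proof}

This proves (A) $\Rightarrow$ (B) in Theorem B. Clearly (B) implies (C) and (D). The next section shows that both fail when (A) does.

\section{$C_c^\omega(\Rm)\not\subset\rmdiv(\Lip_\loc(\Rm;\Rm))$ when $\sum\omega(1/n!)=\infty$}

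\begin{Empty}[A Riesz product]\label{P.riesz}
Fix smooth, nonnegative, $1$-periodic functions $\sigma,\theta,h$ on $\R$ such that
\[
\theta,h\leq1,\qquad\theta=1\text{ on }\spt\sigma,\qquad\theta h=0,\qquad\bar\sigma=1,\qquad\bar\theta\leq\tfrac18,\qquad\bar h\geq\tfrac34.
\]
Here a bar denotes the mean over a period. Fix nonnegative $\rho_0,\Theta_0\in\calD(U(0,1))$ with $\int\rho_0=1$, $\Theta_0\leq1$, and $\Theta_0=1$ on $\spt\rho_0$. For a large constant $\Lambda$, chosen below, put
\[
\lambda_j=\Lambda^j(j!)^2,\qquad\gamma_j=\frac{\lambda_{j-1}}{\lambda_j}=\frac1{\Lambda j^2}.
\]
Let $i(j)=1$ for odd $j$ and $i(j)=2$ for even $j$. For a periodic function $b$, write $b_j(x)=b(\lambda_jx_{i(j)})$. Define, for $j,n\geq1$,
\[
\rho_j=\rho_{j-1}\sigma_j,\qquad\Theta_j=\Theta_{j-1}\theta_j,\qquad u_n=\sum_{j\leq n,\ j\text{ odd}}(\rho_{j-1}-\rho_j).
\]
\begin{enumerate}
\item[(A)] {\it For a suitable $\Lambda=\Lambda(m)$ and all $j$,
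\[
\tfrac34\leq\int\rho_j\leq\tfrac54,\qquad e_j:=\frac{\|D\rho_j\|_{L_1}}{\lambda_j}+\frac{\|D^2\rho_j\|_{L_1}}{\lambda_j^2}\leq C,\qquad\int\rho_jh_{j+1}\geq\tfrac12,\qquad\int\rho_j\theta_{j+1}\leq\tfrac14.
\]}
\end{enumerate}
{\it Proof.} For $b\in\{\sigma,\theta,h\}$, integrate by parts against a periodic primitive of $b-\bar b$. Together with Leibniz's rule, this gives
\[
\Big|\int\rho_{j-1}b_j-\bar b\int\rho_{j-1}\Big|\leq C_0\gamma_je_{j-1},\qquad e_j\leq C_0\gamma_je_{j-1}+C_0\int\rho_{j-1},
\]
where $C_0\geq\max\{1,e_0\}$ does not depend on $\Lambda\geq1$. Choose $\Lambda$ so that $4C_0^2\sum_j\gamma_j\leq\frac1{16}$. By induction, $e_j\leq4C_0$ and $|\int\rho_j-1|\leq\frac1{16}$. The last two inequalities follow on taking $b=h$ and $b=\theta$. \qed
\begin{enumerate}
\item[(B)] {\it Let $c_1\geq c_2\geq\cdots\geq0$ and $f=\sum_{j\text{ odd}}c_j\Theta_{j-1}h_j$. At each point at most one term of this sum is nonzero, and
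\[
\int u_nf\geq\frac14\sum_{j\leq n,\ j\text{ odd}}c_j.
\]}
\end{enumerate}
{\it Proof.} If $l>j$ then $\Theta_{l-1}$ contains the factor $\theta_j$, and $\theta_jh_j=0$. This proves the first assertion. Now let $j$ be odd. Where $\rho_{j-1}\neq0$ we have $\Theta_{j-1}=1$, so $f\geq c_jh_j$. Where $\rho_j\neq0$ we have $h_l=0$ for $l\leq j$. Only terms of index at least $j+2$ remain there, so $f\leq c_j\theta_{j+1}$. By (A), $\int(\rho_{j-1}-\rho_j)f\geq c_j/2-c_j/4$. \qed
\begin{enumerate}
\item[(C)] {\it For all $n$ and all Lipschitz $v:U(0,1)\to\Rm$ we have $|\int u_n\rmdiv v|\leq C\Lip v$.}
\end{enumerate}
{\it Proof.} Fix $j$ and let $i=i(j)$. Let $S$ be a periodic primitive of $\sigma-1$, and put $T=S_j/\lambda_j$. Then $\rho_j-\rho_{j-1}=\rho_{j-1}D_iT$, and $D_lT=0$ for $l\neq i$. For such $l$ and a smooth function $V$, two integrations by parts give
\[
\int(\rho_j-\rho_{j-1})D_lV=\int T\,(D_l\rho_{j-1}\,D_iV-D_i\rho_{j-1}\,D_lV).
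\]
By mollification this holds for Lipschitz $V$. By (A), the right side is at most $C\gamma_j\Lip V$ in absolute value.

For odd $j$, this lets us replace $\rmdiv v$ by $D_1v_1$ in $\int(\rho_{j-1}-\rho_j)\rmdiv v$. For even $j$, it shows that $\int(\rho_{j-1}-\rho_j)D_1v_1$ is negligible. The total error is at most $C\sum\gamma_j\Lip v\leq C\Lip v$. Up to this error,
\[
\int u_n\rmdiv v\quad\text{equals}\quad\sum_{j=1}^n\int(\rho_{j-1}-\rho_j)D_1v_1=\int(\rho_0-\rho_n)D_1v_1.
\]
The last integral is bounded by $C\Lip v$, by (A). \qed
\end{Empty}

\begin{Theorem}\label{T.nolip}
If $\sum_n\omega(1/n!)=\infty$, there is $f\in C_c^\omega(\Rm)$, supported in $U(0,1)$, which is not the divergence of a Lipschitz vector field in $U(0,1)$.
\end{Theorem}

\begin{proof}
Take $c_j=\omega(1/\lambda_j)$ in \ref{P.riesz}(B). The $j^{th}$ term $f_j$ of $f$ takes values in $[0,c_j]$, and $\Lip f_j\leq Cc_j\sum_{l\leq j}\lambda_l\leq Cc_j\lambda_j$. By concavity of $\omega$,
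\[
|f_j(x)-f_j(y)|\leq C\omega(1/\lambda_j)\min\{1,\lambda_j|x-y|\}\leq C\omega(|x-y|).
\]
Since $f=\sup_jf_j$, we get $[f]_\omega\leq C$.

For large $j$ we have $\lambda_j\leq(j!)^3\leq(3j)!$. As $\omega$ is monotone, it follows that $\sum_{j\text{ odd}}c_j=\infty$. Thus $\int u_nf\to\infty$ by \ref{P.riesz}(B), and \ref{P.riesz}(C) excludes a Lipschitz solution.
\end{proof}

The next result is the sharp form of \cite[Theorem B]{DP}. As there, we superpose rescaled blocks on balls accumulating at a point.

\begin{Theorem}\label{T.noC1}
If $\sum_n\omega(1/n!)=\infty$, there is $f\in C_c^\omega(\Rm)$ which is the divergence of a compactly supported Lipschitz vector field, but of no $C^1$ vector field.
\end{Theorem}

\begin{proof}
{\bf (i)} Let $a_n=(2^{-n},0,\ldots,0)$ and $\varrho_n=2^{-n-2}$ for $n\geq1$. The balls $U_n=U(a_n,\varrho_n)$ have disjoint closures. Translate and rescale the function of Theorem \ref{T.nolip}, and subtract a test function with the same integral. This gives a member of $C^\omega$ with integral zero, supported in $U(a_n,\varrho_n/4)$. Its seminorm $\|\cdot\|_{U_n}$ is infinite, by Lemma \ref{L.dual}.

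Its mollifications are bounded for $[\cdot]_\omega$. Their seminorms $\|\cdot\|_{U_n}$ are finite, and tend to infinity by lower semicontinuity. After normalising one of them, we obtain $f_n\in\calD_\#(U(a_n,\varrho_n/2))$ with
\[
\|f_n\|_{U_n}=1,\qquad[f_n]_\omega\leq2^{-n}.
\]

{\bf (ii)} Lemma \ref{L.dual} gives a field on $U_n$ with Lipschitz constant at most $1$ whose divergence is $f_n$ plus a constant. The constant is at most $m$ in absolute value, since $f_n$ vanishes near the boundary of $U_n$. Hence $f_n=\rmdiv v_n$ in $U_n$ with $\Lip(v_n,U_n)\leq2$. Apply Lemma \ref{L.cut} with a cutoff equal to $1$ on $B(a_n,\varrho_n/2)$. We obtain $\tilde v_n$, supported in the closure of $U_n$, with $\rmdiv\tilde v_n=f_n$ and $\Lip\tilde v_n\leq C$.

{\bf (iii)} The function $f=\sum f_n$ belongs to $C_c^\omega(\Rm)$. It is the divergence of the compactly supported Lipschitz field $\sum\tilde v_n$. Every neighbourhood of $0$ contains some $U_n$, on which $f=f_n$. So $\tau_f(0)\geq1$, and Theorem \ref{T.char} excludes a $C^1$ solution.
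\end{proof}

\section{Linear solution operators}

Let $Y_\omega$ be the Banach space of functions in $C^\omega(\Rm)$ supported in $B(0,2)$, with norm $[\cdot]_\omega$. We give $\Lip(U(0,1);\Rm)$ the norm $\|v\|_\infty+\Lip v$.

\begin{Theorem}\label{T.lin}
There is a bounded linear map $T:Y_\omega\to\Lip(U(0,1);\Rm)$ with $\rmdiv Tf=f$ in $U(0,1)$ for all $f$ if and only if $\omega$ satisfies \eqref{eq.dini}.
\end{Theorem}

\begin{proof}
Under \eqref{eq.dini} the gradient of the Newtonian potential is such a map. Conversely, let $T$ be given. In this proof $C$ may depend on $T$, on $\omega$ and on the fixed functions $\psi$ and $\beta$ below, but not on $n$.

{\bf (i)} Fix $n\geq2$. Let $\Phi$ be a mollifier supported in $U(0,2^{-n})$, and let $T'f=\Phi*Tf$ on $U(0,1/2)$. This field is smooth, and its $C^1$ norm is at most $C[f]_\omega$. For $\vphi\in\calD(U(0,1))$ write $\vphi_y=\vphi(\cdot-y)$. For $\chi\in\calD(U(0,1/2))$ define
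\[
I_i(\chi,\vphi)=\int\chi(y)\,(T'\vphi_y)_i(y)\,dy,\qquad I_{ij}(\chi,\vphi)=\int\chi(y)\,\big(D_j(T'\vphi_y)_i\big)(y)\,dy.
\]
Both are bounded by $C\|\chi\|_{L_1}[\vphi]_\omega$. The map $y\mapsto\vphi_y$ from $U(0,1/2)$ to $Y_\omega$ is smooth. Differentiating $y\mapsto(T'\vphi_y)_i(y)$ and integrating against $\chi$, we find
\begin{equation}\label{eq.I}
I_i(\chi,D_j\vphi)=I_{ij}(\chi,\vphi)+I_i(D_j\chi,\vphi).
\end{equation}

{\bf (ii)} Fix a nonzero, nonnegative $\beta\in\calD((1,2))$. With $r=|x|$, define
\[
h(r)=\sum_{k=2}^n\omega(2^{-k})\beta(2^kr),\qquad A_{ij}(x)=h(r)\frac{x_ix_j}{r^2},\qquad u(x)=h(r)-(m-1)\int_r^1\frac{h(t)}t\,dt.
\]
Then $A_{ij}$ and $u$ belong to $\calD(U(0,1))$, and $u$ is constant on $U(0,2^{-n})$. Both $\sum_jD_jA_{ij}$ and $D_iu$ equal $(h'(r)+(m-1)h(r)/r)\,x_i/r$. Hence $E_{ij}=A_{ij}-u\delta_{ij}$ satisfies
\[
\sum_jD_jE_{ij}=0,\qquad E_{ij}=\sum_lD_l(x_jE_{il}).
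\]

Fix $\psi\in\calD(U(0,1/2))$ with $\int\psi=1$. Since $T$ inverts the divergence, $\sum_iI_{ii}(\psi,u)=(\Phi*u)(0)=u(0)$. Take $\chi=\psi$ and $\vphi=E_{ij}$ in \eqref{eq.I}, and sum over $i$ and $j$. We get
\[
u(0)=\sum_{i,j}I_{ij}(\psi,A_{ij})+\sum_{i,j,l}I_i\big(D_j\psi,D_l(x_jE_{il})\big).
\]
A second use of \eqref{eq.I} gives
\begin{equation}\label{eq.u0}
|u(0)|\leq C\sum_{i,j}[A_{ij}]_\omega+C\sum_{i,j,l}[x_jE_{il}]_\omega.
\end{equation}

{\bf (iii)} For $0<r\leq1$ we have $|h|\leq C\omega(r)$ and $|h'|\leq C\omega(r)/r$. Since $\omega(t)/t$ is nonincreasing, also $|u|+|\nabla u|\leq C\omega(r)/r$. So each function $\vphi$ on the right of \eqref{eq.u0} satisfies
\[
|\vphi(x)|\leq C\omega(|x|),\qquad|\nabla\vphi(x)|\leq C\omega(|x|)/|x|.
\]
These bounds imply $[\vphi]_\omega\leq C$. Indeed, let $|y|\leq|x|$ and $d=|x-y|$. If $d\geq|x|/2$, use the first bound. Otherwise the segment $[x,y]$ stays at distance at least $d$ from the origin, and we use the second.

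Thus $|u(0)|\leq C$. But $|u(0)|$ is a fixed positive multiple of $\sum_{k=2}^n\omega(2^{-k})$, and $n$ is arbitrary.
\end{proof}

We give $Z=\rmdiv(C^1(\Rm;\Rm))$ the quotient Fr\'echet topology. By the open mapping theorem, $Z$ modulo constants is isomorphic to the dual space identified in \cite[Theorem 6.8]{DP}.

\begin{Corollary}\label{C.lin}
The map $\rmdiv:C^1(\Rm;\Rm)\to Z$ has no continuous linear right inverse. The same is true if $Z$ is taken modulo constants.
\end{Corollary}

\begin{proof}
Let $\omega=\omega_1$ be as in \eqref{eq.example}. By Corollary \ref{C.suff}, $Y_\omega\subset Z$, and the inclusion is continuous by the closed graph theorem. A right inverse would restrict to a map as in Theorem \ref{T.lin}, although $\omega$ fails \eqref{eq.dini}. A right inverse $R$ modulo constants would give a genuine one, namely $f\mapsto Rf+\frac1m\big(f(0)-(\rmdiv Rf)(0)\big)\,\mathrm{id}$.
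\end{proof}

\section{The constant in Ornstein's non-inequality}

Here $m=2$ and $\mathbb{T}=\R/2\pi\Z$. We write $\phi_{ij}=D_iD_j\phi$. It suffices to consider real polynomials, since allowing complex ones at most doubles the constant $K_N$ in \eqref{eq.KN}.

\begin{Theorem}\label{T.orn}
For all sufficiently large $N$,
\[
C^{-1}\frac{\log N}{\log\log N}\leq K_N\leq C\frac{\log N}{\log\log N}.
\]
\end{Theorem}

\begin{proof}
{\bf (i)} Let $\phi$ have degree at most $N$, with $\|\phi_{11}\|_{L_1}+\|\phi_{22}\|_{L_1}=1$. Let $f$ be continuous and periodic, with $|f|\leq1$. For $n\geq4$, apply Proposition \ref{P.main} with $r_k=n^{-k/2}$, $0\leq k\leq n$. It gives $v$ with $\rmdiv v=S_{r_n}f-S_1f$ and $\|Dv\|_\infty\leq Cn$. For $\chi\in\calD(\R^2)$,
\[
\Big|\int\chi_{12}\rmdiv v\Big|=\Big|\int(\chi_{11}D_2v_1+\chi_{22}D_1v_2)\Big|\leq Cn\big(\|\chi_{11}\|_{L_1}+\|\chi_{22}\|_{L_1}\big).
\]
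Take $\chi=\phi\,\psi(\cdot/R)$ with a nonzero, nonnegative $\psi\in\calD(\R^2)$. Divide by $R^2$ and let $R\to\infty$. Since $S_r$ is symmetric and $f$ is arbitrary, we obtain
\[
\|S_{r_n}\phi_{12}-S_1\phi_{12}\|_{L_1(\mathbb{T}^2)}\leq Cn.
\]

The Fourier coefficients of $\phi_{12}$ are bounded by $C$, because $2|\xi_1\xi_2|\leq\xi_1^2+\xi_2^2$. Hence $\|S_1\phi_{12}\|_{L_1}\leq C$. By Bernstein's inequality,
\[
\|\phi_{12}-S_{r_n}\phi_{12}\|_{L_1}\leq Cr_n\|\nabla\phi_{12}\|_{L_1}\leq C_1r_nN\|\phi_{12}\|_{L_1}.
\]
Choose the least $n\geq4$ with $n^{n/2}\geq2C_1N$. Then $\|\phi_{12}\|_{L_1}\leq Cn\leq C\log N/\log\log N$.

{\bf (ii)} For the lower bound we use the notation of \ref{P.riesz}. Let $P$ be periodic with $P''=\sigma-1$, and put
\[
\chi=\sum_{j=1}^n\lambda_j^{-2}\rho_{j-1}P_j\in\calD(U(0,1)).
\]
Consider the matrix whose only nonzero entry is $\rho_j-\rho_{j-1}$, in position $(i(j),i(j))$. By \ref{P.riesz}(A), the Hessian of the $j^{th}$ term of $\chi$ differs from this matrix by at most $C\gamma_j$ in $L_1$. Summing,
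\[
\|\triangle\chi\|_{L_1}+\|\chi_{12}\|_{L_1}+\|\chi_{11}+u_n\|_{L_1}\leq C.
\]
Taking all $c_j=1$ in \ref{P.riesz}(B) shows that $\|u_n\|_{L_1}\geq n/8$. Leibniz's rule gives $\|D^3\chi\|_\infty\leq C^n\lambda_n^3\leq\lambda_n^4$ for large $n$.

{\bf (iii)} Let $\phi$ be the periodisation of $\chi\big(\frac{x_1+x_2}{\sqrt2},\frac{x_1-x_2}{\sqrt2}\big)$. Under this change of variables, $\phi_{11}$ and $\phi_{22}$ correspond to $\frac12\triangle\chi\pm\chi_{12}$, and $\phi_{12}$ corresponds to $\chi_{11}-\frac12\triangle\chi$. Hence
\[
\|\phi_{11}\|_{L_1}+\|\phi_{22}\|_{L_1}\leq C,\qquad\|\phi_{12}\|_{L_1}\geq n/C-C.
\]
Convolve $\phi$ with the product Fej\'er kernel of degree $N$. This kernel is a probability density with first moment at most $CN^{-1/2}$. The first bound is therefore preserved, and $\phi_{12}$ changes by at most $CN^{-1/2}\lambda_n^4$ in $L_1$. Choose the largest $n$ with $\lambda_n^8\leq N$. Then $K_N\geq n/C-C$. Since $\log\lambda_n\leq Cn\log n$, we have $n\geq C^{-1}\log N/\log\log N$.
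\end{proof}

\section*{Tool and computational resource disclosure}

This paper was written by a large language model. None of its proofs relies on machine computation, and none has been formally verified.

\end{document}
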